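# Functions of independent random variables concentrate like sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maurer and Pontil extended the sub-Gaussian and sub-exponential tail bounds for independent sums to general functions of independent variables. We prove that such a transfer holds with no assumption on the tails. Up to an absolute constant, every $L_p$ norm of $f-\mathbb Ef$ is bounded by that of the sum of its conditionally independent one-coordinate fluctuations. We prove companion comparisons for all convex functions and for tail probabilities. In particular, the scalar Pisier inequality on the discrete cube holds with an absolute constant, in place of the known $O(\sqrt p)$. For $\ell_r$-valued functions we show that the best constant has order $1+\log_+(r/p)$. The case $p=2$ solves a problem of Hytönen and Naor.

## 1. Introduction

Let $X=(X_1,\dots,X_n)$ have independent coordinates with arbitrary laws $\mu_k$, and let $f=f(X)$ be real and integrable. Let $X'$ be an independent copy of $X$, and let $\varepsilon_k$ be uniform signs, independent of each other and of everything else. Write $x^{k\to y}$ for $x$ with its $k$-th coordinate replaced by $y$. The operator $E_k$ integrates out the $k$-th coordinate, and $D_k=I-E_k$.

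The *centered conditional versions* of $f$ at $x$, in the terminology of [MP], are
$$\xi_k^x=D_kf(x^{k\to X'_k})=f(x^{k\to X'_k})-E_kf(x).$$
For fixed $x$ they are independent and centered. Put
$$L_xf=\sum_k\xi_k^x,\qquad Lf=L_Xf,$$
$$\Delta_kf=f(X)-f(X^{k\to X_k'}),\qquad Sf=\sum_k\varepsilon_k\Delta_kf .$$
Given $X$, both $Lf$ and $Sf$ are sums of independent variables, so the classical theory applies to them. If $f$ is itself a sum, then $L_xf$ has the law of $f-\mathbb Ef$.

Maurer and Pontil sought to convert tail bounds for sums into bounds for general functions. The underlying question is whether $f-\mathbb Ef$ is *always* as concentrated as these sums.

### 1.1 Previous results

**General product spaces.**

- The Efron–Stein inequality [ES] says that $\|f-\mathbb Ef\|_2\le\|Lf\|_2$.
- The moment inequalities of Boucheron, Bousquet, Lugosi and Massart [BBLM] give $\|f-\mathbb Ef\|_p\le C\sqrt p\,\|Sf\|_p$ for $p\ge2$. In such a comparison the factor $\sqrt p$ turns Gaussian tails into exponential ones.
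- Particular classes of tails were treated in [MP], and then in [LL, KS, MF].
- Recently Eshima, Esposito and Paudice [EEP] proved, for $f$ bounded above, that $\mathbb Ee^{f-\mathbb Ef}\le\operatorname{ess\,sup}_x\mathbb Ee^{L_xf}$. This transfers Chernoff bounds. It needs exponential moments, uniformly in $x$.

**The discrete cube.** On the uniform cube $\{-1,1\}^n$, the variable $Lf$ has the law of $\sum_k\varepsilon_kD_kf(X)$. For a Banach space $B$, let $P_p(B)$ be the least constant in Pisier's inequality [Pis]
$$\|f-\mathbb Ef\|_{L_p(B)}\le P_p(B)\Big\|\sum_k\varepsilon_kD_kf\Big\|_{L_p(B)},$$
required for all $n$ and all $f:\{-1,1\}^n\to B$.

- Talagrand [T] proved that $P_p(\mathbb R)<\infty$. The best bound I know of is $O(\sqrt p)$; see [IV, §4.1]. Wagner [W] obtained an absolute constant for $p=\infty$.
- For $p<\infty$, Ivanisvili, van Handel and Volberg [IHV] proved that $P_p(B)<\infty$ exactly when $B$ has finite cotype. Their bound grows linearly in $p$, and a bound of order $\sqrt p$ is anticipated in [IV, §4.1].
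- Hytönen and Naor [HN, §1] recorded that $c\log r\le P_2(\ell_r)\le Cr$ for $r>2$. They posed the correct order as an open problem.

### 1.2 New results

The first three theorems hold for every integrable $f$ on every product space.

**Theorem 1 (moments).** For $1\le p\le\infty$,
$$\|f-\mathbb Ef\|_p\le150\,\|Lf\|_p .$$

**Theorem 2 (convex order).** For every convex $\Phi:\mathbb R\to\mathbb R$,
$$\mathbb E\,\Phi(f-\mathbb Ef)\le\mathbb E\,\Phi(52\,Sf).$$

**Theorem 3 (tails).** For every even convex $\Phi:\mathbb R\to\mathbb R$,
$$\mathbb E\,\Phi(f-\mathbb Ef)\le\operatorname*{ess\,sup}_x\ \mathbb E\,\Phi(324\,L_xf).$$
In particular, if $\mathbb P(|L_xf|>t)\le G(t)$ for all $t>0$ and almost all $x$, then
$$\mathbb P(|f-\mathbb Ef|>648\,t)\le\frac1t\int_t^\infty G(\tau)\,d\tau .$$

The last assertion is the case $\Phi(y)=(|y|/324-t)_+$.

Sums show that all three comparisons are optimal up to the numerical constants, which I have not optimized. Their natural common strengthening would be $\mathbb E\Phi(f-\mathbb Ef)\le\mathbb E\Phi(C\,Lf)$ for all convex $\Phi$. Section 7 shows that this is false.

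**Theorem 4 (Pisier's constant).**

(a) For every Banach space $B$ and $1\le q\le p<\infty$, we have $P_p(B)\le P_q(B)+51$. Hence, by [IHV], $\sup_pP_p(B)<\infty$ whenever $B$ has finite cotype.

(b) There is an absolute $c>0$ such that for all $1\le p,r<\infty$,
$$c\Big(1+\log_+\frac rp\Big)\le P_p(\ell_r)\le370+\log_+\frac rp .$$

Thus $P_2(\ell_r)\asymp\log r$ for $r\ge2$. The upper bound is the new part. The lower bound is Talagrand's example with the dependence on $p$ tracked.

### 1.3 Examples of the transfer

Let $V=\sum_kE_k(D_kf)^2$ be the sum of the conditional variances.

*Rosenthal inequalities.* For $p\ge2$ and an absolute $C$,
$$\|f-\mathbb Ef\|_p\le C\Big(\sqrt p\,\|\sqrt V\|_p+p\,\big\|\max_k|\xi_k^X|\big\|_p\Big),$$
$$\|f-\mathbb Ef\|_p\le\frac{Cp}{\log p}\Big(\|\sqrt V\|_p+\Big(\sum_k\|D_kf\|_p^p\Big)^{1/p}\Big).$$
For sums these are in [Pin] and [JSZ]. Apply them to $L_xf$, integrate in $x$, and use Theorem 1. The variable $V$ need not be bounded.

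*Fuk–Nagaev inequality.* Suppose $q>2$, $V\le v$ and $\sum_kE_k|D_kf|^q\le A$ almost surely. Then
$$\mathbb P(|f-\mathbb Ef|>t)\le2e^{-c_qt^2/v}+C_qA\,t^{-q}.$$
This follows from the same inequality for sums [N] and Theorem 3.

## 2. Preliminaries

**Reduction to finite spaces.** Choose increasing finite partitions of the coordinate spaces such that the corresponding conditional expectations $f_N$ converge to $f$ almost surely. Then $Lf_N$ and $Sf_N$ are the conditional expectations of $Lf$ and $Sf$, given the signs and the cells containing $X$ and $X'$. By Jensen's inequality, replacing $f$ by $f_N$ does not increase the right sides in Theorems 1–3.

We may assume $\Phi\ge0$ by subtracting an affine function, and then Fatou's lemma applies to the left sides. So **from now on every coordinate space is finite and every point has positive mass**. The case $p=\infty$ of Theorem 1 follows by letting $p\to\infty$.

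**Sums.** Let $Y_k$ be independent and centered, let $c_k\in[0,1]$, and let $\Phi$ be even and convex. Then
$$\mathbb E\Phi\Big(\sum c_kY_k\Big)\le\mathbb E\Phi\Big(\sum Y_k\Big),\qquad \mathbb E\Phi\Big(\sum\varepsilon_kY_k\Big)\le\mathbb E\Phi\Big(2\sum Y_k\Big).\tag{1}$$
The first bound is Jensen's inequality when all $c_k\in\{0,1\}$, and it extends by convexity. The second follows by splitting the sum according to the signs. For $p\ge2$ we deduce
$$\sum\mathbb E|Y_k|^p\le\mathbb E\Big(\sum Y_k^2\Big)^{p/2}\le\mathbb E\Big|\sum\varepsilon_kY_k\Big|^p\le2^p\,\mathbb E\Big|\sum Y_k\Big|^p.\tag{2}$$

For vectors $a_k$ in any Banach space, $Y=\sum\varepsilon_ka_k$ satisfies $\|Y\|_2\le\sqrt2\|Y\|_1$ [LO]. It also satisfies the hypercontractive bound $\|Y\|_r\le\sqrt{(r-1)/(p-1)}\,\|Y\|_p$ for $1<p\le r$ [Bo]. Together these give
$$\|Y\|_r\le2\sqrt{r/p}\,\|Y\|_p\qquad(1\le p\le r<\infty).\tag{3}$$

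**Resampling.** For $s\in[0,1]$ let $T_s=\prod_k(sI+(1-s)E_k)$, and let $T_s^k$ be the same product without its $k$-th factor. These operators are contractions on every $L_p$. We have $T_sg(x)=\int g\,dm_{x,s}$, where
$$m_{x,s}=\bigotimes_km_k,\qquad m_k=s\delta_{x_k}+(1-s)\mu_k .$$
Also $T_0=\mathbb E$, $T_1=I$, $\frac d{ds}T_s=\sum_kD_kT_s^k$ and $D_kT_s=sD_kT_s^k$. Writing $w_k=T_s^kg$, we obtain the standard covariance formula
$$\operatorname{Cov}(f,g)=\int_0^1J(s)\,ds,\qquad J(s)=\sum_k\mathbb E[D_kf\,D_kw_k].\tag{4}$$
If $Z\sim m_{x,s}$ and $s<1$, then $w_k(x^{k\to y})=\mathbb E[g(Z)\mid Z_k=y]$.

**Lemma 5.** Let $(a_k,v_k)$, $k\le n$, be independent pairs of nonnegative random variables. Put $\sigma^2=\sum\mathbb Ev_k^2$ and $\tilde v_k=v_k\mathbf 1\{\sum_{j\ne k}v_j^2\le2\sigma^2\}$. Then
$$\mathbb E\,a_kv_k\le2\,\mathbb E\,a_k\tilde v_k,\qquad\sum_k\tilde v_k^2\le2\sigma^2+\max_kv_k^2 .$$

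*Proof.* The event in the indicator is independent of $(a_k,v_k)$, and has probability at least $1/2$ by Markov's inequality. If some $\tilde v_k\neq0$, then $\sum_jv_j^2\le2\sigma^2+v_k^2$. ∎

## 3. Proof of Theorem 1

### 3.1 The case $p\ge2$

We take a function that maximizes the ratio of the two sides. Maximality forces a certain Dirichlet form to be large, and a large Dirichlet form forces $Lf$ to be large.

Put $\varphi(y)=|y|^{p-2}y$. The product in the proof of the next lemma is suggested by Latała's formula for moments of sums [La].

**Lemma 6.** Let $z_k$ be independent and centered, and put $\theta_k=\mathbb E[z_k\varphi(1+z_k)]/\mathbb E|1+z_k|^p$. Then
$$\sum_k\theta_k\le\frac12+\frac52(12e)^p\,\Big\|\sum_kz_k\Big\|_p^p .$$

*Proof.* We have $\theta_k\ge0$ because $\varphi$ is increasing. We have $\theta_k\le2$ by Hölder's inequality and $\|z_k\|_p\le2\|1+z_k\|_p$. Moreover,
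$$(1+\theta_k)\|1+z_k\|_p^p=\mathbb E[(1+2z_k)\varphi(1+z_k)]\le\|1+2z_k\|_p\|1+z_k\|_p^{p-1}.$$
Since $\|1+z_k\|_p\ge1$, this gives $1+\theta_k\le\|1+2z_k\|_p$.

Fix an index set $A$ and put $y_A=\|\sum_{k\in A}z_k\|_p$. Let $e_j$ be the $j$-th elementary symmetric polynomial in $(z_k)_{k\in A}$. Color the elements of $A$ independently and uniformly with $j$ colors. The product of the $j$ monochromatic sums, averaged over colorings, equals $j!\,j^{-j}e_j$.

For each coloring these sums are independent, and each has $L_p$ norm at most $y_A$ by (1). Hence $\|e_j\|_p\le(j^j/j!)\,y_A^j\le(ey_A)^j$. Therefore
$$1+\sum_{k\in A}\theta_k\le\prod_{k\in A}\|1+2z_k\|_p=\Big\|\prod_{k\in A}(1+2z_k)\Big\|_p\le\sum_{j\ge0}(2ey_A)^j .$$
So $\sum_{k\in A}\theta_k>1/2$ implies $y_A>1/(6e)$.

Now split the indices greedily into $N$ blocks, each with $\theta$-sum in $(1/2,5/2]$, and a remainder with $\theta$-sum at most $1/2$. Applying (2) to the block sums gives $N(6e)^{-p}\le2^p\|\sum_kz_k\|_p^p$. Finally, $\sum_k\theta_k\le\frac12+\frac52N$. ∎

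**Step 1: an extremal function.** Since $\|Lf\|_2^2=\sum_k\|D_kf\|_2^2$, the operator $L$ is injective on the finite-dimensional space of centered functions. So the maximum $K$ of $\|f\|_p/\|Lf\|_p$ over this space is attained. Take a maximizer with $\|f\|_p=1$ and $\|Lf\|_p=1/K$.

The variable $\xi_k^x$ does not depend on $x_k$, and $D_kT_s=sT_s^kD_k$. Hence $L(T_sf)=s\,T_s(Lf)$, where $T_s$ on the right acts in the variable $x$. Consequently
$$\|T_sf\|_p\le K\|L(T_sf)\|_p\le s,$$
with equality at $s=1$. Comparing the left derivatives of $\|T_sf\|_p^p$ and $s^p$ at $s=1$ gives
$$\sum_k\mathbb E[\varphi(f)D_kf]\ge1.\tag{5}$$

**Step 2: bounding the Dirichlet form.** Define $\theta_k=E_k[\varphi(f)D_kf]/E_k|f|^p$, with $0/0=0$. As before, $0\le\theta_k\le2$. Since $\theta_k$ does not depend on $x_k$, the left side of (5) equals $\mathbb E\big[|f|^p\sum_k\theta_k\big]$.

Fix $x$ with $f(x)\ne0$, and let $A=\{k:|D_kf(x)|\le|f(x)|/2\}$. For $k\notin A$,
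$$|f(x)|^p\theta_k(x)\le2\cdot2^p|D_kf(x)|^p .$$
For $k\in A$ we have $E_kf(x)/f(x)\ge1/2$. Put $z_k=\xi_k^x/E_kf(x)$. Then $\theta_k(x)$ is exactly the quantity in Lemma 6. By (1), $\|\sum_{k\in A}z_k\|_p\le2\|L_xf\|_p/|f(x)|$. Thus
$$|f(x)|^p\sum_{k\in A}\theta_k(x)\le\frac12|f(x)|^p+\frac52(24e)^p\|L_xf\|_p^p .$$

Integrate in $x$. By (2), $\sum_k\mathbb E|D_kf|^p\le2^p\|Lf\|_p^p$. So (5) yields
$$1\le\frac12+\Big(\frac52(24e)^p+2\cdot4^p\Big)K^{-p}.$$
Hence $K^p\le5.1\,(24e)^p$, and $K\le\sqrt{5.1}\cdot24e<150$.

### 3.2 The case $1\le p<2$

Let $q\in(2,\infty]$ be conjugate to $p$. Fix $g$, $x$ and $s<1$. Put $m=m_{x,s}$ and $v_k=D_kw_k(x^{k\to X_k'})$. With $Z\sim m$, the bound $m_k\ge(1-s)\mu_k$ and orthogonality give
$$(1-s)\sum_k\mathbb Ev_k^2\le\sum_k\operatorname{Var}\big(\mathbb E[g(Z)\mid Z_k]\big)\le\|g\|_{L_2(m)}^2 .$$
Also $|v_k|\le2\|g\|_\infty$. Riesz–Thorin interpolation for the linear map $g\mapsto(v_k)_k$, from $L_q(m)$ to $\ell_q(L_q)$, gives
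$$\big\|\max_k|v_k|\big\|_q\le2(1-s)^{-1/2}\|g\|_{L_q(m)}.$$

Khintchine's inequality and (1) give $\|(\sum_k(\xi_k^x)^2)^{1/2}\|_p\le2\sqrt2\|L_xf\|_p$. Apply Lemma 5 to the pairs $(|\xi_k^x|,|v_k|)$, followed by the Cauchy–Schwarz and Hölder inequalities:
$$\sum_k\mathbb E|\xi_k^xv_k|\le2\cdot2\sqrt2\,\|L_xf\|_p\cdot\frac{\sqrt2+2}{\sqrt{1-s}}\,\|g\|_{L_q(m)} .$$

The average over $x$ of $\sum_k\mathbb E[\xi^x_kv_k]$ is $J(s)$. Hölder's inequality in $x$ therefore gives $J(s)\le20(1-s)^{-1/2}\|Lf\|_p\|g\|_q$. By (4) and duality, $\|f-\mathbb Ef\|_p\le40\|Lf\|_p$. ∎

## 4. Proof of Theorem 2

The classical estimate of $J(s)$ has the nonintegrable singularity $(1-s)^{-1}$. We improve it to $(1-s)^{-1/2}$ by charging each pair $\{x,x^{k\to y}\}$ to the point where $T_sg$ is larger. One-sided gradients of this kind go back to Talagrand [T].

The first lemma is a variant of Montgomery-Smith's lower bound for Rademacher sums [MS].

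**Lemma 7.** Let $u\in(0,1]$, and let $b_k\in[0,1]$ satisfy $\sum b_k^2\le\frac13\log(e/u)$. For real $a_k$, $Y=\sum\varepsilon_ka_k$ and $t\ge0$,
$$u\sum_k|a_k|b_k\le2\big(tu+\mathbb E(|Y|-t)_+\big).$$

*Proof.* We may assume $a_k\ge0$. The Riesz product $Q=\prod(1+\varepsilon_kb_k)\ge0$ satisfies
$$\mathbb EQ=1,\qquad\mathbb E[YQ]=\sum a_kb_k,\qquad\mathbb EQ^4=\prod(1+6b_k^2+b_k^4)\le e^{6\sum b_k^2}\le(e/u)^2 .$$
Write $W=tu+\mathbb E(|Y|-t)_+$, and use $uQ\le\min(uQ,1)+(uQ)^2/4$. The first term contributes $\mathbb E[|Y|\min(uQ,1)]\le W$. The second contributes
$$\frac{u^2}4\,\mathbb E[|Y|Q^2]\le\frac{eu}4\|Y\|_2\le\frac{e\sqrt2}4\,u\,\mathbb E|Y|\le W.\qquad∎$$

**Lemma 8 (local estimate).** Fix $x$ and $s\in(0,1)$, and put $m=m_{x,s}$. Let $a_k$ be a real function of $X_k'$, and let $Y=\sum\varepsilon_ka_k$. For $g\ge0$ define
$$\Gamma(g)=\sum_k\mathbb E\Big[|a_k|\,\big(T_sg(x)-T_sg(x^{k\to X_k'})\big)_+\Big].$$

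(i) If $0\le g\le1$ and $t\ge0$, then $\Gamma(g)\le\dfrac{14}{\sqrt{1-s}}\big(t\,T_sg(x)+\mathbb E(|Y|-t)_+\big)$.

(ii) For all $g\ge0$ and conjugate exponents $r,r'$, we have $\Gamma(g)\le\dfrac{14}{\sqrt{1-s}}\|Y\|_r\|g\|_{L_{r'}(m)}$.

*Proof.* (i) We may assume $g\not\equiv0$, so that $u=T_sg(x)>0$. The probability measure $(g/u)\,m$ has relative entropy at most $\log(1/u)$ with respect to $m$. Its $k$-th marginal has density $\rho_k(y)=w_k(x^{k\to y})/u$ with respect to $m_k$.

Let $\psi(z)=z\log z-z+1\ge0$. Relative entropy with respect to a product measure dominates the sum of the marginal relative entropies. Hence
$$\sum_k\int\big[s\,\psi(\rho_k(x_k))+(1-s)\,\psi(\rho_k(y))\big]\,\mu_k(dy)\le\log(1/u).\tag{6}$$

Put $b_k=s\,(\rho_k(x_k)-\rho_k(X_k'))_+$, so that $\Gamma(g)=u\sum_k\mathbb E|a_k|b_k$. Since $\int\rho_k\,dm_k=1$, we have $\rho_k(x_k)\le1/s$, and so $0\le b_k\le1$.

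On $(0,1/s]$ we have $\psi''\ge s$. Thus for $0\le\beta\le\alpha\le1/s$,
$$s\psi(\alpha)+(1-s)\psi(\beta)\ge\psi\big(s\alpha+(1-s)\beta\big)+\tfrac12s^2(1-s)(\alpha-\beta)^2 .$$
With (6) this gives $\sum_k\mathbb Eb_k^2\le2\log(1/u)/(1-s)$.

Lemma 5 now provides functions $\tilde b_k\in[0,1]$ of $X'$ with
$$\Gamma(g)\le2u\,\mathbb E\sum_k|a_k|\tilde b_k,\qquad\sum_k\tilde b_k^2\le\frac{4\log(e/u)}{1-s}.$$
Condition on $X'$ and apply Lemma 7 to the numbers $\sqrt{(1-s)/12}\;\tilde b_k$. This proves (i), since $4\sqrt{12}<14$.

(ii) Let $Y^*$ be the decreasing rearrangement of $|Y|$, and $g^*$ that of $g$ under $m$. Recall that $\inf_{t\ge0}\big(tu+\mathbb E(|Y|-t)_+\big)=\int_0^uY^*$. The functional $\Gamma$ is subadditive and positively homogeneous. Applying (i) to the level sets of $g$ gives
$$\frac{\sqrt{1-s}}{14}\,\Gamma(g)\le\int_0^\infty\!\!\int_0^{m(g>\lambda)}Y^*(\tau)\,d\tau\,d\lambda=\int_0^1Y^*g^*.$$
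Hölder's inequality finishes the proof. ∎

**Proof of Theorem 2.** Fix $0\le g\le1$ and $t\ge0$, and put $W=t\,\mathbb Eg+\mathbb E(|Sf|-t)_+$.

*The range $s\ge1/2$.* Exchanging $X_k$ and $X_k'$ shows that, for every function $h$,
$$\mathbb E[D_kf\,D_kh]=\tfrac12\mathbb E[\Delta_kf\,\Delta_kh]=\mathbb E[\Delta_kf\,(\Delta_kh)_+].$$
Take $h=T_sg$, and apply Lemma 8(i) conditionally on $X$ with $a_k=\Delta_kf$. This gives
$$J(s)\le\frac{14\,W}{s\sqrt{1-s}} .$$

*The range $s\le1/2$.* Construct a random point $Z$ coordinate by coordinate. If $\varepsilon_k=-1$, let $Z_k=X_k'$. If $\varepsilon_k=1$, let $Z_k=X_k$ with probability $2s$, and otherwise let $Z_k$ be a fresh sample from $\mu_k$. Given $X$, the law of $Z$ is $m_{X,s}$. In particular $Z$ has the law of $X$.

Averaging over the $Z_j$ with $j\ne k$ gives
$$\begin{aligned}\mathbb E[\varepsilon_k\Delta_kf\,g(Z)]&=\mathbb E\Big[\Delta_kf\,\Big(s\,w_k(X)+(\tfrac12-s)E_kw_k(X)-\tfrac12w_k(X^{k\to X_k'})\Big)\Big]\\&=(s+\tfrac12)\,\mathbb E[D_kf\,D_kw_k].\end{aligned}$$
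Hence $(s+\frac12)J(s)=\mathbb E[Sf\cdot g(Z)]\le W$.

*Conclusion.* We have
$$\int_{1/2}^1\frac{ds}{s\sqrt{1-s}}=2\log(1+\sqrt2)<1.77.\tag{7}$$
So (4) gives $\operatorname{Cov}(f,g)\le(\log2+14\cdot1.77)W\le26W$. Take $g=\mathbf 1\{f-\mathbb Ef>26t\}$. Since $Sf$ is symmetric,
$$\mathbb E(f-\mathbb Ef-26t)_+\le26\,\mathbb E(|Sf|-t)_+=52\,\mathbb E(Sf-t)_+\le\mathbb E(52\,Sf-26t)_+ .$$
The same holds for $-f$. This proves the theorem for the functions $(\pm y-\tau)_+$ with $\tau\ge0$. Every convex function on $\mathbb R$ is an affine function plus a positive mixture of these, and both random variables are centered. ∎

## 5. Proof of Theorem 3

Let $R_k=\int_0^1T_s^k\,ds$, so that $f-\mathbb Ef=\sum_kR_kD_kf$. We will truncate each $D_kf$ in this formula.

For $h_k=D_kf$ the next lemma is the inequality of [EEP]. We need it for arbitrary $h_k$. Averaging over orderings also appears in [HN, KS].

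**Lemma 9.** For any functions $h_1,\dots,h_n$,
$$\mathbb E\exp\Big(\sum_kR_kh_k\Big)\le\max_x\prod_k(E_ke^{h_k})(x).$$

*Proof.* Put $\Lambda_k=\log E_ke^{h_k}$. Given an ordering of the coordinates, obtain $G_k$ from $h_k-\Lambda_k$ by integrating out the coordinates that come after $k$. Jensen's inequality gives $E_ke^{G_k}\le1$. Integrating from the last coordinate to the first yields $\mathbb E\exp(\sum G_k)\le1$.

Order the coordinates by independent uniform labels in $[0,1]$. Conditioning on the label of $k$ shows that the average of $G_k$ is $R_k(h_k-\Lambda_k)$. By Jensen's inequality, $\mathbb E\exp\big(\sum R_k(h_k-\Lambda_k)\big)\le1$.

Finally, $\Lambda_k$ does not depend on $x_k$. Therefore $\sum R_k\Lambda_k=\int_0^1T_s(\sum\Lambda_k)\,ds\le\max_x\sum\Lambda_k(x)$. ∎

**Proof of Theorem 3.** Assume $\mathbb Ef=0$, $\Phi(0)=0$ and $\Phi\not\equiv0$. Let $a>0$ satisfy $\mathbb E\Phi(4L_xf)\le a$ for all $x$. It suffices to prove $\mathbb E\Phi(f/81)\le a$, and then to rescale $\Phi$.

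Choose $t_0>0$ with $\Phi(2t_0)=4a$. Fix $t\ge t_0$ and put $\delta=a/\Phi(2t)\le1/4$. Define
$$c_t(y)=\max(-t,\min(y,t)),\qquad h_k=D_k\big(c_t(D_kf)\big),\qquad F_t=\sum_kR_kh_k.$$

**Step 1: small jumps.** Fix $x$, write $\xi_k=\xi_k^x$, and put
$$\zeta_k=h_k(x^{k\to X_k'})=c_t(\xi_k)-\mathbb Ec_t(\xi_k).$$
Both $\zeta_k$ and $\xi_k-\zeta_k$ are centered nondecreasing functions of $\xi_k$. For convex $\Psi$, Chebyshev's association inequality therefore gives
$$\mathbb E\Psi(\xi_k)-\mathbb E\Psi(\zeta_k)\ge\mathbb E[\Psi_+'(\zeta_k)(\xi_k-\zeta_k)]\ge0 .$$
Replacing one variable at a time and using (1), we get $\mathbb E\Phi(2\sum_{k\in A}\zeta_k)\le a$ for every index set $A$. By Doob's maximal inequality, for every $i$,
$$\mathbb P\Big(\max_l|\zeta_{i+1}+\dots+\zeta_l|>t\Big)\le\delta .$$

We iterate this bound, following Hoffmann-Jørgensen [HJ]. Stop the partial sums each time they move by more than $t$ from their value at the previous stop. Each such move is at most $3t$, because $|\zeta_k|\le2t$. By independence, $\mathbb P(|\sum\zeta_k|>3tj)\le\delta^j$ for every integer $j\ge0$.

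With $\lambda=\log(1/\delta)/(6t)$ it follows that
$$\mathbb Ee^{\lambda|\sum\zeta_k|}\le\sum_{j\ge0}\delta^j\delta^{-(j+1)/2}\le2\delta^{-1/2}.$$
This holds for every $x$, so Lemma 9 gives $\mathbb Ee^{\pm\lambda F_t}\le2\delta^{-1/2}$. Using $y_+\le e^{\lambda y}/(e\lambda)$, we obtain
$$\mathbb E(|F_t|-15t)_+\le\frac{4\delta^2}{e\lambda}\le7t\delta^2.\tag{8}$$

**Step 2: large jumps.** Each $R_k$ is a contraction on $L_1$, so
$$\mathbb E|f-F_t|\le2\sum_k\mathbb E(|D_kf|-t)_+.$$
Let $M_x=\max_k|\xi_k^x|$. By Jensen's inequality and (1),
$$\mathbb E\Phi(2M_x)\le\mathbb E\Phi\Big(2\sum\varepsilon_k\xi_k^x\Big)\le a.$$
Hence $\mathbb P(M_x>t_0)\le1/4$ and $\mathbb EM_x\le t_0$.

The sum $\sum_k(|\xi_k^x|-t)_+\mathbf 1\{\max_{j\ne k}|\xi_j^x|\le t_0\}$ has at most one nonzero term. By independence, $\sum_k\mathbb E(|\xi_k^x|-t)_+\le\frac43\mathbb E(M_x-t)_+$. Put $M=M_X$. Together with (8) we get
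$$\mathbb E(|f|-15t)_+\le\frac{7ta^2}{\Phi(2t)^2}+3\,\mathbb E(M-t)_+\qquad(t\ge t_0).\tag{9}$$
At $t=t_0$ this gives $\mathbb E|f|\le19t_0$.

**Step 3: integration.** Write $\Phi(y)=\int_{[0,\infty)}(|y|-t)_+\,\nu(dt)$ for a positive measure $\nu$. Then
$$H(t):=\int_{[0,t]}\tau\,\nu(d\tau)\le t\,\nu[0,t]\le\Phi(2t).$$
The Stieltjes measure $dH$ gives mass at most $y$ to the set $\{H\le y\}$. Therefore
$$\int_{[t_0,\infty)}\frac{t\,\nu(dt)}{\Phi(2t)^2}\le\int\frac{dH}{\max(H,4a)^2}\le\int_0^\infty\frac{dy}{\max(y,4a)^2}=\frac1{2a}.$$

Now integrate $\mathbb E(|f|-15t)_+$ against $\nu$. The range $t<t_0$ contributes at most $19t_0\,\nu[0,t_0]\le76a$. By (9), the range $t\ge t_0$ contributes at most $\frac72a+3\,\mathbb E\Phi(M)\le5a$. Thus $15\,\mathbb E\Phi(f/15)\le81a$, and convexity gives $\mathbb E\Phi(f/81)\le a$. ∎

## 6. Proof of Theorem 4

We now work on the uniform cube. Formula (4) remains valid for $B$-valued $f$ and $B^*$-valued $g$.

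We first recall the classical estimate behind Pisier's inequality. Let $Z_k=x_k$ with probability $s$ and $Z_k=X_k'$ otherwise, independently in $k$. Then $Z\sim m_{x,s}$ and $\mathbb E[x_kX_k'\,g(Z)]=(1-s)D_kw_k(x)$. So for all $a_k\in B$,
$$\sum_k\langle a_k,D_kw_k(x)\rangle\le\frac1{1-s}\Big\|\sum_k\varepsilon_ka_k\Big\|_{L_p(B)}\|g\|_{L_{p'}(m_{x,s};B^*)}.\tag{10}$$

Next consider a scalar pair $(F,g)$ with $g\ge0$. Flipping $x_k$ changes the sign of both $D_kF$ and $D_kw_k$. Hence for this pair
$$J(s)=2\sum_k\mathbb E[(D_kF)_+\,D_kw_k].\tag{11}$$
On the cube, $s\,(D_kw_k(x))_+=\mathbb E\big(T_sg(x)-T_sg(x^{k\to X_k'})\big)_+$. So Lemma 8(ii) gives, for $1\le r<\infty$,
$$J(s)\le\frac{28}{s\sqrt{1-s}}\;\mathbb E\Big[\Big\|\sum_k\varepsilon_k(D_kF(X))_+\Big\|_{L_r(\varepsilon)}\|g\|_{L_{r'}(m_{X,s})}\Big].\tag{12}$$

**Part (a).** For $s\le1/2$ use (11) and (10). For $s\ge1/2$ use (12) with $r=p$. Apply Hölder's inequality in $X$, integrate in $s$ using (7), and take the supremum over $g\ge0$ with $\|g\|_{p'}\le1$. Since $2\log2+28\cdot1.77<51$, we get
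$$\|(F-\mathbb EF)_+\|_p\le51\,\Big\|\sum_k\varepsilon_k(D_kF)_+\Big\|_p .$$

Take $F=\|f-\mathbb Ef\|_B$, and let $\ell_x\in B^*$ be a norming functional for $f(x)-\mathbb Ef$. Then $D_kF(x)\le\ell_x(D_kf(x))$. The $L_p$ norm of a scalar Rademacher sum is nondecreasing in the absolute values of its coefficients, by (1). Hence
$$\|f-\mathbb Ef\|_{L_p(B)}\le\|f-\mathbb Ef\|_{L_1(B)}+51\,\|Lf\|_{L_p(B)} .$$
The first term on the right is at most $P_q(B)\|Lf\|_{L_q(B)}\le P_q(B)\|Lf\|_{L_p(B)}$. This proves (a).

**Part (b), upper bound.** Let $p\le r$. Let $f=(f_i)$ take values in $\ell_r$, and let $g=(g_i)$ satisfy $\|g\|_{L_{p'}(\ell_{r'})}\le1$. Apply (12) to the pairs $(f_i,(g_i)_+)$ and $(-f_i,(g_i)_-)$. Summing over $i$ with Hölder's inequality gives
$$J(s)\le\frac{56}{s\sqrt{1-s}}\;\mathbb E\Big[\Big\|\sum_k\varepsilon_kD_kf(X)\Big\|_{L_r(\varepsilon;\ell_r)}\|g\|_{L_{r'}(m_{X,s};\ell_{r'})}\Big].$$

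Use (3) on the first factor, $r'\le p'$ on the second, and then Hölder's inequality in $X$. Together with (10) this yields
$$J(s)\le\min\Big\{\frac1{1-s},\ \frac{112\sqrt{r/p}}{s\sqrt{1-s}}\Big\}\,\|Lf\|_{L_p(\ell_r)}.$$
Integrate, using the first bound for $s\le1-p/(2r)$ and the second otherwise. This gives
$$P_p(\ell_r)\le\log(2r/p)+317\qquad(p\le r).$$
For $p>r$, part (a) gives $P_p(\ell_r)\le P_r(\ell_r)+51\le370$.

**Part (b), lower bound.** Linear functions show that $P_p(\ell_r)\ge1$. For the logarithm we follow [T]. Let $n=\lceil r\rceil$ and $A=\sqrt{pn}\ge1$. With $d$ the Hamming distance, define
$$f(x)=\big(\log(A+d(x,y))\big)_{y\in\{-1,1\}^n}\in\mathbb R^{2^n}.$$
On this space $\|\cdot\|_\infty\le\|\cdot\|_r\le4\|\cdot\|_\infty$. The coordinate $y=x$ shows that
$$\|f(x)-\mathbb Ef\|_\infty\ge\mathbb E\log\Big(1+\frac{d(X,x)}A\Big)\ge\frac12\log\Big(1+\frac n{2A}\Big).$$

Fix $x,y$ and put $d=d(x,y)$. The $y$-coordinate of $2D_kf(x)$ equals $-\alpha$ when $x_k=y_k$, where $0\le\alpha\le1/(A+d)$. At the other $d$ indices, if there are any, it equals $\beta$, where $0\le\beta\le1/d$. Therefore
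$$\Big\|\sum_k\varepsilon_kD_kf(x)\Big\|_\infty\le\frac{|\sum_k\varepsilon_k|}{2A}+1 .$$
The right side has $L_p$ norm at most $3/2$. Hence $P_p(\ell_r)\ge\frac1{12}\log\big(1+\frac12\sqrt{r/p}\big)$. ∎

## 7. The common strengthening is false

**Proposition 10.** For every $C>0$ there are a product space, a function $f$ and an even convex $\Phi$ such that $\mathbb E\Phi(f-\mathbb Ef)>\mathbb E\Phi(C\,Lf)$.

*Proof.* Let $H_j=\sum_{i=1}^j1/i$ with $H_0=0$, and fix $n$ with $H_n>2C+2$. Let the $X_k$ be Bernoulli variables with mean $\rho\le1/n$. Let $N_0$ count the zeros of $X$, and let $N_1'$ count the ones of $X'$. Take $f=H_n-H_{N_0}$ and $\Phi(y)=(|y|-2C)_+$.

As $\rho\to0$ we have $\mathbb Ef\to0$. The event $N_0=0$ therefore gives $\mathbb E\Phi(f-\mathbb Ef)\ge\rho^n$ for small $\rho$.

On the other hand, $\xi_k^X=(X_k'-\rho)/(1+\#\{j\ne k:X_j=0\})$. Hence $|Lf|\le N_1'/\max(N_0,1)+1$. So $|Lf|>2$ forces $N_1'>N_0$, which means that $X$ and $X'$ together contain at least $n+1$ ones. Thus $\mathbb E\Phi(C\,Lf)=O(\rho^{n+1})$, and the claim follows for small $\rho$. ∎

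## References

[BBLM] S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, Moment inequalities for functions of independent random variables, *Ann. Probab.* 33 (2005).

[Bo] C. Borell, On the integrability of Banach space valued Walsh polynomials, *Séminaire de Probabilités XIII* (1979).

[EEP] H. Eshima, A. R. Esposito, A. Paudice, A one-sided McDiarmid-type inequality for heavy tails via reverse KL tensorization, arXiv:2610.21103.

[ES] B. Efron, C. Stein, The jackknife estimate of variance, *Ann. Statist.* 9 (1981).

[HJ] J. Hoffmann-Jørgensen, Sums of independent Banach space valued random variables, *Studia Math.* 52 (1974).

[HN] T. Hytönen, A. Naor, Pisier's inequality revisited, *Studia Math.* 215 (2013); arXiv:1207.5375.

[IHV] P. Ivanisvili, R. van Handel, A. Volberg, Rademacher type and Enflo type coincide, *Ann. of Math.* 192 (2020).

[IV] P. Ivanisvili, A. Volberg, Banach space valued Pisier and Riesz type inequalities on discrete cube, arXiv:2105.14563.

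[JSZ] W. B. Johnson, G. Schechtman, J. Zinn, Best constants in moment inequalities for linear combinations of independent and exchangeable random variables, *Ann. Probab.* 13 (1985).

[KS] A. Kroshnin, A. Suvorikova, Bernstein-type and Bennett-type inequalities for unbounded matrix martingales, arXiv:2411.07878.

[La] R. Latała, Estimation of moments of sums of independent real random variables, *Ann. Probab.* 25 (1997).

[LL] S. Li, Y. Liu, Concentration and moment inequalities for general functions of independent random variables with heavy tails, *J. Mach. Learn. Res.* 25 (2024).

[LO] R. Latała, K. Oleszkiewicz, On the best constant in the Khinchin–Kahane inequality, *Studia Math.* 109 (1994).

[MF] M. Mollenhauer, C. Fiedler, Fuk–Nagaev inequality in smooth Banach spaces: optimum bounds for distributions of heavy-tailed martingales, arXiv:2512.10012.

[MP] A. Maurer, M. Pontil, Some Hoeffding- and Bernstein-type concentration inequalities, arXiv preprint, February 2021.

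[MS] S. Montgomery-Smith, The distribution of Rademacher sums, *Proc. Amer. Math. Soc.* 109 (1990).

[N] S. V. Nagaev, Large deviations of sums of independent random variables, *Ann. Probab.* 7 (1979).

[Pin] I. Pinelis, Optimum bounds for the distributions of martingales in Banach spaces, *Ann. Probab.* 22 (1994).

[Pis] G. Pisier, Probabilistic methods in the geometry of Banach spaces, *Lecture Notes in Math.* 1206 (1986).

[T] M. Talagrand, Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem, *Geom. Funct. Anal.* 3 (1993).

[W] R. Wagner, Notes on an inequality by Pisier for functions on the discrete cube, *Lecture Notes in Math.* 1745 (2000).
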